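\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,enumitem}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\R}{\mathbb R}\newcommand{\A}{\mathbb A}
\newcommand{\cD}{\mathcal D}\newcommand{\cF}{\mathcal F}\newcommand{\cK}{\mathcal K}\newcommand{\cU}{\mathcal U}\newcommand{\cS}{\mathcal S}
\newcommand{\md}[1]{\ (\mathrm{mod}\ #1)}
\DeclareMathOperator{\Disc}{Disc}\DeclareMathOperator{\ct}{ct}\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator*{\Res}{Res}
\DeclareMathOperator*{\Osum}{\sum{}^*}
\renewcommand{\leq}{\leqslant}\renewcommand{\geq}{\geqslant}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\newtheorem*{notation}{Notation}

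\begin{document}

\title{Cubic discriminants beyond the square-root barrier}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The discriminants of cubic fields are shown to have level of distribution greater than $1/2$. This gives a secondary term and a power saving for the average $6$-torsion of quadratic class groups, and sharp lower bounds for multiplicative functions that vanish on half of the primes.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

What can be proved about the average of a multiplicative function over an integer sequence depends on the level of distribution of the sequence. Any positive level determines the order of magnitude for a wide class of functions. This goes back to Wolke~\cite{Wolke} and was established in great generality by Chan--Koymans--Pagano--Sofos~\cite{CKPS}. Finer questions have a threshold at level $1/2$. The hyperbola method needs this much for the divisor function, and the half-dimensional sieve needs strictly more to produce sums of two squares.

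The leading application of~\cite{CKPS}, made in~\cite{CKPS2}, is to fundamental discriminants $D$ weighted by $h_3(D)$, where $h_n(D):=\#\mathrm{Cl}(\Q(\sqrt D))[n]$. By class field theory, this is a sequence of discriminants of cubic fields. Its level of distribution was studied by Belabas--Fouvry~\cite{BF} and Taniguchi--Thorne~\cite{TT}, and Bhargava--Taniguchi--Thorne~\cite{BTT} reached moduli of size $X^{1/2-\epsilon}$. Koymans--Lemke Oliver--Sofos--Thorne~\cite{KLST} improved this to $X^{1/2}(\log X)^{-5}$. They remark in~\cite[\S2]{KLST} that going to $X^{1/2}$ or further ``seems quite difficult'', and they relate the problem to subconvexity for Shintani zeta functions in the level aspect, the known results~\cite{HL} being in the $t$-aspect.

We pass this barrier in Theorems~\ref{tMain} and~\ref{tFields}. The consequences for multiplicative functions are Theorems~\ref{tAsymp} and~\ref{tLower}.

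\subsection{The level of distribution}
Let $\cD^\pm(X)$ be the set of fundamental discriminants $D$ with $1<\pm D\leq X$. Davenport and Heilbronn~\cite{DH} proved that the average of $h_3$ over $\cD^\pm(X)$ tends to $c^\pm$, where $c^+:=4/3$ and $c^-:=2$.

\begin{theorem}[The level of distribution]\label{tMain}
There is an absolute constant $\delta>0$ such that for all $X\geq2$ we have
\[
\sum_{q\leq X^{1/2+\delta}}\ \max_{\substack{m\leq X^\delta\\ a\in\Z}}\ \max_{Y\leq X}\
\Bigg|\sum_{\substack{D\in\cD^\pm(Y)\\ D\equiv aq\md{mq}}}\big(h_3(D)-c^\pm\big)\Bigg|\ll X^{1-\delta}.
\]
\end{theorem}

Let $N^\pm(Y,q)$ be the number of cubic fields, up to isomorphism, whose discriminant is divisible by $q$ and satisfies $0<\pm\Disc\leq Y$. Put $C^+:=1/(12\zeta(3))$ and $C^-:=1/(4\zeta(3))$.

\begin{theorem}[Cubic fields]\label{tFields}
With the same $\delta$ we have
\[
\sum_{q\leq X^{1/2+\delta}}\mu(q)^2\max_{Y\leq X}\Big|N^\pm(Y,q)-C^\pm Y\prod_{p\mid q}\frac{p+1}{p^2+p+1}\Big|\ll X^{1-\delta}.
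\]
\end{theorem}

\begin{remark}[The barrier]
The binary cubic forms with a double root modulo $q$ make up about $q$ lattices of index $q^2$ in $\Z^4$, and we count them in a region of volume about $X$. When $q=X^{1/2}$, each lattice is expected to have $O(1)$ points in the region. Poisson summation, which underlies~\cite{TT,BTT,KLST}, then returns a sum of the same shape and length.
\end{remark}

\begin{remark}[The method]
After rescaling, these lattices are symplectic. As the double root varies and $\mathrm{SL}_2(\R)$ acts, they sweep out a single closed orbit of volume about $q$ in the space of symplectic lattices. The acting group is the symmetric cube of $\mathrm{SL}_2$, which is maximal in $\mathrm{Sp}_4$. The orbit is therefore equidistributed with a power saving, by work of Einsiedler--Margulis--Venkatesh~\cite{EMV} in the adelic form due to Einsiedler--Margulis--Mohammadi--Venkatesh~\cite{EMMV}. The number of lattice points is an unbounded function on this space, and we use the average over $q$ to control the lattices with a short vector. The truncation of such a function follows Eskin--Margulis--Mozes~\cite{EMM}, and closed orbits of this kind were applied to quadratic forms by Ellenberg--Venkatesh~\cite{EV}.
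\end{remark}

\begin{remark}[Limitations]
The constant $\delta$ is a small multiple of the exponent in~\cite{EMMV}, and we have not computed it. We prove nothing for an individual modulus $q$.
\end{remark}

\subsection{The asymptotic}
Define
\[
Z(s):=(1+2^{1-2s}+2^{2-3s})\prod_{p>2}\Big(1+\frac2{p^s}\Big),\qquad
Z_1(s):=(1+2^{1-3s})\prod_{p\equiv1\md4}\Big(1+\frac2{p^s}\Big).
\]
These continue meromorphically to $\Re s>1/2$, with a double and a simple pole at $s=1$ respectively.

\begin{theorem}[The asymptotic]\label{tAsymp}
Fix Dirichlet characters $\chi_1,\chi_2$ and a residue class $b\md m$. Then
\begin{equation}\label{eConv}
\sum_{\substack{D\in\cD^\pm(X)\\ D\equiv b\md m}}\big(h_3(D)-c^\pm\big)\,(\chi_1*\chi_2)(|D|)\ll X^{1-\delta}.
\end{equation}
Furthermore,
\begin{align*}
\sum_{D\in\cD^-(X)}h_6(D)&=\Res_{s=1}\frac{Z(s)}{2}\frac{X^s}{s}+O(X^{1-\delta}),\\
\sum_{D\in\cD^+(X)}h_6(D)&=\Res_{s=1}\frac{Z(s)+2Z_1(s)}{6}\frac{X^s}{s}+O(X^{1-\delta}).
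\end{align*}
\end{theorem}

\begin{remark}[Earlier work on $6$-torsion]
Both residues have the form $AX\log X+BX$. The order of magnitude $X\log X$ was found in~\cite{CKPS2}. The constant $A$ was found in~\cite{KLST}, with error term $O(X(\log\log X)^{7/2})$ for negative discriminants, and it was observed there that level $1/2$ would allow the hyperbola method. The term $BX$ and the power saving are new.
\end{remark}

\subsection{The lower bound}
The lower bound in~\cite[Theorem 1.13]{CKPS} is for functions that are bounded away from $0$ on integers with few prime factors. A level greater than $1/2$ lets us treat functions that vanish on half of the primes.

\begin{theorem}[The lower bound]\label{tLower}
Fix $A\geq1$ and let $F(n)=\prod_{p\mid n}F(p)$, where $F(p)=0$ for $p\equiv3\md4$ and $A^{-1}\leq F(p)\leq A$ for all other primes. Then for all large $X$ we have
\[
\sum_{D\in\cD^+(X)}\big(h_3(D)-1\big)F(D)\asymp_A\frac{X}{\log X}\prod_{p\leq X}\Big(1+\frac{F(p)}p\Big).
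\]
In particular, the number of cubic fields whose discriminant is fundamental, at most $X$ and a sum of two squares is $\asymp X/\sqrt{\log X}$.
\end{theorem}

\begin{notation}
We write $\psi(q):=\prod_{p\mid q}(p+1)$, and $\tau$ for the divisor function. The number $\epsilon>0$ is arbitrarily small and implied constants may depend on it. In \S\S\ref{sPrelim}--\ref{sLevel} the letter $q$ always denotes an odd square-free positive integer. The main symbols are introduced as follows.
\begin{center}
\begin{tabular}{|l|l|}\hline
$V,\ H,\ G,\ \Gamma,\ \Lambda_{q,\rho},\ \nu_q,\ \nu,\ \cF$ & Start of \S\ref{sPrelim}\\ \hline
$\lambda(L)$ & Before Lemma~\ref{lCount}\\ \hline
$\kappa,\ \cS$ & Lemma~\ref{lEMMV}\\ \hline
$\eta,\ \phi_q,\ r_q,\ W_q$ & Definition~\ref{dWeights}\\ \hline
$T,\ \lambda_0,\ Q_0,\ K$ & Equation~\eqref{eParam}\\ \hline
\end{tabular}
\end{center}
\end{notation}

\section{Preliminary lemmas}\label{sPrelim}

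Let $V$ be the space of binary cubic forms $f=f_0u^3+f_1u^2v+f_2uv^2+f_3v^3$, with norm $\|f\|:=\max|f_i|$ and discriminant
\[
\Disc f=f_1^2f_2^2-4f_0f_2^3-4f_1^3f_3-27f_0^2f_3^2+18f_0f_1f_2f_3.
\]
For integral $f$, let $\ct(f)$ be the greatest common divisor of the $f_i$. The group $H:=\mathrm{SL}_2$ acts faithfully by $(hf)(u,v)=f((u,v)h)$. It preserves $\Disc$ and the non-degenerate alternating form
\[
[f,f']:=3(f_0f_3'-f_3f_0')-(f_1f_2'-f_2f_1'),
\]
so we regard $H$ as a subgroup of $G:=\mathrm{Sp}(V)$. Let $\Gamma:=\mathrm{SL}_2(\Z)$. The symbol $\Osum$ denotes a sum over $\Gamma$-orbits of irreducible $f\in V(\Z)$, each weighted by the reciprocal of the order of its stabiliser.

Define $s_q(f_0,f_1,f_2,f_3):=(f_0,f_1,qf_2,qf_3)$ and $\Lambda_q:=s_qV(\Z)$. Then $[s_qf,s_qf']=q[f,f']$, and we have
\begin{equation}\label{eDiscq}
\Disc(s_qf)/q\in-4f_1^3f_3+q\,\Z[f_0,f_1,f_2,f_3].
\end{equation}
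For $\rho\in\mathbb P^1(\Z/q\Z)$, let $\Lambda_{q,\rho}$ be the lattice of integral forms that vanish to order at least $2$ at $\rho$ modulo every $p\mid q$. Thus $\Lambda_{q,(0:1)}=\Lambda_q$. The group $\Gamma$ permutes these $\psi(q)$ lattices transitively, and the stabiliser of $\Lambda_q$ is $\Gamma_0(q)$. Put
\[
\nu_q(f):=\#\{\rho: f\in\Lambda_{q,\rho}\},\qquad \nu(f):=\sum_q\nu_q(f).
\]
The function $\nu_q(f)$ is multiplicative in $q$. A non-zero cubic form over $\mathbb F_p$ has at most one multiple root, and this root is rational. Hence $\nu_p(f)=p+1$ if $p\mid\ct(f)$, and otherwise $\nu_p(f)$ is the indicator of $p\mid\Disc f$. In particular,
\begin{equation}\label{eNu}
\nu(f)\leq\tau(|\Disc f|)\ct(f)\qquad(\Disc f\neq0).
\end{equation}

Let $\cF$ be Gauss's fundamental domain for $\Gamma\backslash H(\R)$, and normalise the Haar measure $dh$ so that $\cF$ has measure $1$. Every $h\in\cF$ can be written as
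$\left(\begin{smallmatrix}1&0\\x&1\end{smallmatrix}\right)\left(\begin{smallmatrix}t^{-1}&0\\0&t\end{smallmatrix}\right)k$
with $|x|\leq1/2$, $t=t(h)\gg1$ and $k\in\mathrm{SO}_2(\R)$. The operator norms of $h^{\pm1}$ on $V(\R)$ are $O(t^3)$. We let $\cF_T:=\{h\in\cF:t(h)\leq T\}$, so that $\cF\setminus\cF_T$ has measure $O(T^{-2})$.

\begin{lemma}\label{lBox}
Let $h\in\cF$ and $E,Q\geq1$. The following sums are over $f\in V(\Z)$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item The sum of $\nu(f)$ over irreducible $f$ with $\|h^{-1}f\|\leq E$ is $O(E^{4+\epsilon})$.
\item The sum of $\nu(f)$ over reducible $f$ with $\Disc f\neq0$ and $\|h^{-1}f\|\leq E$ is $O((t(h)^3E)^{3+\epsilon})$.
\item The sum of $\sum_{q\leq Q}\nu_q(f)$ over $f$ with $\Disc f=0$ and $0<\|f\|\leq E$ is $O(QE^{2+\epsilon})$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (a) and (b) we have $|f_i|\ll t^{2i-3}E$ and $\Disc f\ll E^4$. By~\eqref{eNu}, a form of content $k$ has $\nu(f)\ll E^\epsilon k$. An irreducible form has $f_0\neq0$, so the box containing $f/k$ has all sides $\gg1$, and there are $O((E/k)^4)$ such forms of content $k$. Summing over $k$ proves (a).

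For $B\geq1$ there are $O(B^{3+\epsilon})$ reducible forms of norm at most $B$. Indeed, if $f_0f_3\neq0$, then the numerator and denominator of a rational root divide $f_0f_3$, and this root together with $f_0,f_1,f_3$ determines $f_2$. Taking $B\ll t^3E/k$ and summing over $k$ proves (b).

In (c) we have $f=\ell^2\ell'$ with integral linear forms $\ell,\ell'$, where $\ell$ is primitive and $\|\ell\|^2\|\ell'\|\asymp\|f\|$. The number of such $f$ is $\ll\sum_\ell(E/\|\ell\|^2)^2\ll E^2$. If $\ct(f)=k$ then $\nu_q(f)=\psi(\gcd(q,k))$, and the sum of this over $q\leq Q$ is at most $Q\sum_{e\mid k}\psi(e)/e\ll Qk^\epsilon$.
\end{proof}

We call a lattice $L\subset V(\R)$ \emph{symplectic} if $L=gV(\Z)$ for some $g\in G(\R)$. Such a lattice has covolume $1$, it satisfies $[L,L]\subset\Z$, and its dual with respect to $[\ ,\ ]$ lies in $\frac13L$. Let $\lambda(L)$ be the least norm of a non-zero vector of $L$. By Minkowski's theorem, $\lambda(L)\ll1$.

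\begin{lemma}\label{lCount}
For symplectic $L$ and $B\geq1$ we have $\#\{x\in L:\|x\|\leq B\}\ll B^4\lambda(L)^{-2}$.
\end{lemma}

\begin{proof}
Let $\lambda_1\leq\dots\leq\lambda_4$ be the successive minima. The cardinality is $\ll\prod_i(1+B/\lambda_i)$. Three independent vectors cannot span an isotropic subspace, so two of them satisfy $|[x,y]|\geq1$. Hence $\lambda_3\gg1$, which gives the bound.
\end{proof}

Let $[G]:=G(\Q)\backslash G(\A)$, with its invariant probability measure, and let $\cK$ be the stabiliser of $V(\widehat\Z)$ in $G(\A_{\rm fin})$. A point $g=(g_\infty,g_{\rm fin})$ of $[G]$ determines the symplectic lattice $g_\infty^{-1}(V(\Q)\cap g_{\rm fin}V(\widehat\Z))$, whose minimum we denote by $\lambda(g)$. We need the symplectic case of Siegel's mean value formula, due to Weil~\cite{Weil}: for integrable $\Xi$ on $V(\A)$,
\begin{equation}\label{eSiegel}
\int_{[G]}\sum_{x\in V(\Q)\setminus\{0\}}\Xi(g^{-1}x)\,dg=\int_{V(\A)}\Xi(x)\,dx.
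\end{equation}
Here $dx$ is the product of Lebesgue measure and the measure that gives $V(\widehat\Z)$ volume $1$. Applying~\eqref{eSiegel} to the indicator of a ball shows that the set where $\lambda(g)\leq y$ has measure $O(y^4)$. Summing dyadically, we obtain
\begin{equation}\label{eHaarTail}
\int_{\lambda(g)\leq y}\lambda(g)^{-2}\,dg\ll y^2.
\end{equation}

The next lemma is the case of~\cite[Theorem 1.5]{EMMV} that we need. No projection appears in the main term because $G$ is simply connected. Fix a relatively compact open neighbourhood $\Omega$ of the identity in $G(\R)$, and give $H(\A)$ the Haar measure for which $H(\Q)\backslash H(\A)$ has volume $1$.

\begin{lemma}[Einsiedler--Margulis--Mohammadi--Venkatesh]\label{lEMMV}
There are a constant $\kappa>0$ and a Sobolev norm $\cS$ on $C_c^\infty([G])$ with the following property. Let $\iota:H\to G$ be an embedding over $\Q$ whose image is a maximal proper algebraic subgroup over $\overline\Q$, and let $g\in G(\A)$. Define $\vol(\iota,g)$ as the reciprocal of the measure of $\{h\in H(\A):g^{-1}\iota(h)g\in\Omega\times\cK\}$. Then for all $\varphi\in C_c^\infty([G])$ we have
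\[
\int_{H(\Q)\backslash H(\A)}\varphi(\iota(h)g)\,dh=\int_{[G]}\varphi+O\big(\vol(\iota,g)^{-\kappa}\cS(\varphi)\big),
\]
where the implied constant is independent of $\iota$, $g$ and $\varphi$.
\end{lemma}

The norm $\cS$ is defined in~\cite[Appendix A]{EMMV}. It is built from $L^2$-norms of derivatives of bounded order, weighted by fixed powers of the level and of the height in the cusp. The height is at most a power of $1/\lambda(g)$, up to a constant. Thus there is an absolute constant $N$ with the following property. Suppose that $\varphi$ is invariant under the principal congruence subgroup of $\cK$ of level $r$, that it vanishes where $\lambda(g)<y$ for some $y\leq1$, and that its left-invariant derivatives of order at most $N$ are $O(B)$. Then
\begin{equation}\label{eSob}
\cS(\varphi)\ll(r/y)^NB.
\end{equation}

Let $\cK_0(q)$ be the closure of $\Gamma_0(q)$ in $H(\widehat\Z)$. Since $s_q$ is a symplectic similitude, the formula $\iota_q(h):=s_q^{-1}hs_q$ defines an embedding $H\to G$ over $\Q$.

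\begin{lemma}\label{lOrbit}
If $\varphi\in C_c^\infty([G])$ is right-invariant under $\iota_q(\cK_0(q))$, then
\[
\frac1{\psi(q)}\sum_{\gamma\in\Gamma_0(q)\backslash\Gamma}\int_\cF\varphi\big(q^{1/2}s_q^{-1}\gamma h\big)\,dh=\int_{[G]}\varphi+O\big(q^{-\kappa}\cS(\varphi)\big),
\]
where $q^{1/2}s_q^{-1}\gamma h$ is viewed in $G(\R)\subset G(\A)$.
\end{lemma}

\begin{proof}
We apply Lemma~\ref{lEMMV} with $\iota=\iota_q$ and $g=q^{1/2}s_q^{-1}\in G(\R)$. Strong approximation gives $H(\Q)\backslash H(\A)/\cK_0(q)=\Gamma_0(q)\backslash H(\R)$, and $\iota_q(h)g=q^{1/2}s_q^{-1}h$ for $h\in H(\R)$. Hence the two left-hand sides agree. It remains to check maximality and to find the volume.

As a representation of $H$, the Lie algebra of $G$ is $\mathrm{Sym}^2V$. This is the sum of the Lie algebra of $H$ and an irreducible representation of dimension $7$. A proper algebraic subgroup of $G$ containing $H$ therefore has identity component $H$, and so normalises $H$. The group $H$ has no outer automorphisms. By Schur's lemma its centraliser in $G$ is $\{\pm1\}$, which lies in $H$. Thus $H$ is maximal, and so is its conjugate $\iota_q(H)$.

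At the real place we have $g^{-1}\iota_q(h)g=h$, independently of $q$. At a prime $p$, the condition $\iota_q(h)\in\cK$ says that $h=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$ preserves $\Lambda_q\otimes\Z_p$. This lattice contains $u^3$ and $qv^3$, whose images are $(au+cv)^3$ and $q(bu+dv)^3$. Since $q$ is square-free, these images lie in the lattice only if $a,b,d\in\Z_p$ and $c\in q\Z_p$. Hence the condition at the finite places is $h\in\cK_0(q)$, and $\vol(\iota_q,g)\asymp\psi(q)\geq q$.
\end{proof}

The last two lemmas concern the passage from forms to fields. For a periodic function $\phi$ on $V(\Z)$, let $\mathfrak m(\phi)$ be its mean value. For square-free $r$, let $1_r$ be the indicator of $r^2\mid\Disc f$.

\begin{lemma}\label{lTail}
For $1\leq R\leq X$, with $r$ running over square-free integers, we have
\[
\sum_{r>R}\ \Osum_{|\Disc f|\leq2X}1_r(f)\nu(f)\ll\frac{X^{1+\epsilon}}R,\qquad
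\sum_{r>R}\sum_{q\leq X}\mathfrak m(\nu_q1_r)\ll\frac{X^\epsilon}R.
\]
\end{lemma}

\begin{proof}
The number of orbits with $0<|\Disc f|\leq Y$ and $r^2\mid\Disc f$ is $O(Y^{1+\epsilon}r^{-2+\epsilon})$; see~\cite[Lemma 2.3]{KLST}. If $\ct(f)=k$, we apply this to $f/k$, with $r/\gcd(r,k)$ in place of $r$. By~\eqref{eNu} the first sum is
\[
\ll X^{1+\epsilon}\sum_kk^{-3}\sum_{r>R}\frac{\gcd(r,k)^2}{r^2}\ll\frac{X^{1+\epsilon}}R\sum_kk^{-3}\sum_{e\mid k}e\ll\frac{X^{1+\epsilon}}R.
\]
For the second sum, we have $\mathfrak m(\nu_p)=(p+1)/p^2$ and $\mathfrak m(1_p)\ll p^{-2}$, while~\eqref{eDiscq} gives $\mathfrak m(\nu_p1_p)\leq2(p+1)/p^3$. Hence $\mathfrak m(\nu_q1_r)\ll(qr)^\epsilon\gcd(q,r)/(qr^2)$, which is sufficient.
\end{proof}

We use the Delone--Faddeev correspondence and the Davenport--Heilbronn maximality criterion as presented in~\cite{BST}. Let $\cU_p\subset V(\Z_p)$ be the set of forms whose cubic ring is maximal. Let $\cD_p\subset\Z_p$ be the set of discriminants of maximal orders in \'etale quadratic $\Q_p$-algebras, and let $\cU_p':=\{f:\Disc f\in\cD_p\}$. Then $\cU_p'$ consists of the forms in $\cU_p$ whose algebra is not totally ramified. Both sets are $\Gamma$-invariant and defined modulo $p^2$. They contain every $f$ with $p^2\nmid\Disc f$, and they contain no multiple of $p$.

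\begin{lemma}\label{lLocal}
The proportion of $\cU_p$ on which $p\mid\Disc f$ is $(p+1)/(p^2+p+1)$. The image under $\Disc$ of Haar measure on $\cU'_p$ is a constant multiple of Haar measure on $\cD_p$.
\end{lemma}

\begin{proof}
The first statement is the classical density computation of~\cite{DH}; see~\cite[Table 1]{BTT}. For the second, the image measure is invariant under $\Z_p^{\times2}$, because the twisted action of $\mathrm{GL}_2(\Z_p)$ multiplies $\Disc$ by the square of the determinant. The $\Z_p^{\times2}$-orbits on $\cD_p$ correspond to the quadratic algebras $\mathcal E$, and have Haar measure proportional to $|\Disc\mathcal E|_p$. By the mass formula in~\cite{BST}, the forms giving the maximal order of a cubic algebra $\mathcal C$ have measure proportional to $|\Disc\mathcal C|_p/\#\mathrm{Aut}(\mathcal C)$. If $\mathcal E$ is a field, the only algebra that contributes is $\Q_p\times\mathcal E$, with mass $\frac12|\Disc\mathcal E|_p$. If $\mathcal E$ is split, then $\Q_p^3$ and the unramified cubic field contribute $\frac16+\frac13=\frac12$.
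\end{proof}

\section{The level of distribution}\label{sLevel}

\subsection{Start of the proof}
Fix a sign $\pm$ and let $X$ be large. Let $\eta\in(0,10^{-4}]$ be an absolute constant, to be chosen in \S\ref{ssBulk}. We first prove a smoothed estimate for forms.

\begin{definition}[Admissible weights]\label{dWeights}
A system of admissible weights assigns to each $q\leq X^{1/2+\eta}$
\begin{itemize}
\item a $\Gamma$-invariant function $\phi_q:V(\Z)\to[0,1]$ whose restriction to $\Lambda_q$ is constant on cosets of $r_q\Lambda_q$, for some integer $r_q\leq X^\eta$;
\item a smooth function $W_q:\R\to[0,1]$, supported in $[X^{-\eta},2]$, with $W_q^{(j)}\ll_jX^{j\eta}$ for all $j\geq0$, uniformly in $q$.
\end{itemize}
\end{definition}

If $\overline\phi_q$ is the mean of $\phi_q$ on $\Lambda_q$, then $\mathfrak m(\nu_q\phi_q)=\psi(q)q^{-2}\overline\phi_q$.

\begin{proposition}\label{pSmooth}
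There is a constant $\sigma>0$, depending only on the sign, such that for every system of admissible weights the quantities
\[
S_q:=\Osum_f\nu_q(f)\phi_q(f)W_q\Big(\frac{\pm\Disc f}X\Big),\qquad M_q:=\sigma X\,\mathfrak m(\nu_q\phi_q)\int_\R W_q
\]
satisfy $\sum_{q\leq X^{1/2+\eta}}|S_q-M_q|\ll X^{1-10\eta}$.
\end{proposition}

The group $H(\R)$ acts transitively on $\{\Disc=\pm1\}$, with finite stabilisers. We can therefore fix a smooth function $\Psi\geq0$ on $\{\pm\Disc>0\}$ that is invariant under positive scalars, is compactly supported on $\{\Disc=\pm1\}$, and satisfies $\int_{H(\R)}\Psi(h^{-1}f)\,dh=1$ for all $f$. Put
\[
\Phi_q(f):=W_q(\pm\Disc f)\Psi(f).
\]
This is a smooth function on $V(\R)$. It is supported where $\|f\|\ll1$ and $\Disc f\neq0$, and its derivatives of order $j$ are $O_j(X^{j\eta})$. By homogeneity, the image of $\Psi(f)\,df$ under $\pm\Disc$ is a multiple $\sigma$ of Lebesgue measure. This defines $\sigma$, and gives $\int\Phi_q=\sigma\int W_q$. Unfolding yields
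\begin{equation}\label{eUnfold}
S_q=\int_\cF\ \sum_{\substack{f\in V(\Z)\\ \text{irreducible}}}\nu_q(f)\phi_q(f)\Phi_q(X^{-1/4}h^{-1}f)\,dh.
\end{equation}

Define
\begin{equation}\label{eParam}
T:=X^{20\eta},\qquad\lambda_0:=X^{-10\eta},\qquad Q_0:=X^{1/2-300\eta},\qquad K=K_q:=X^{1/4}q^{-1/2}.
\end{equation}
Then $M_q=\psi(q)K^4\overline\phi_q\int\Phi_q$ and $\sum_qM_q\ll X^{1+\epsilon}$. Let
\[
\Theta_{q,\rho}(h):=\sum_{f\in\Lambda_{q,\rho}}\phi_q(f)\Phi_q(X^{-1/4}h^{-1}f),\qquad S_q':=\sum_\rho\int_{\cF_T}\Theta_{q,\rho}(h)\,dh.
\]
To pass from~\eqref{eUnfold} to $S_q'$, we discard $\cF\setminus\cF_T$ and then insert the reducible forms. By Lemma~\ref{lBox}(a),(b) with $E\asymp X^{1/4}$, we get
\begin{equation}\label{eTrunc}
\sum_q|S_q-S_q'|\ll X^{1+\epsilon}T^{-2}+T^9X^{3/4+\epsilon}\ll X^{1-40\eta+\epsilon}.
\end{equation}

To a triple $(q,\rho,h)$ we attach the lattice
\[
L=L_{q,\rho}(h):=q^{-1/2}h^{-1}\Lambda_{q,\rho}.
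\]
It is symplectic, because $q^{-1/2}s_q\in G(\R)$. The sum $\Theta_{q,\rho}(h)$ is the sum of $\Phi_q(x/K)$ over $x\in L$, against a weight with values in $[0,1]$ that is periodic modulo $r_qL$ and has mean $\overline\phi_q$. Choose $e\in\Lambda_{q,\rho}$ giving a shortest non-zero vector of $L$. We distinguish four cases:
\begin{enumerate}[label=(\roman*)]
\item $q\leq Q_0$,
\item $q>Q_0$, $\lambda(L)<2\lambda_0$ and $\Disc e\neq0$,
\item $q>Q_0$, $\lambda(L)<2\lambda_0$ and $\Disc e=0$,
\item $q>Q_0$ and $\lambda(L)\geq2\lambda_0$.
\end{enumerate}
In the last three cases we have $X^{-\eta/2}\leq K\leq X^{150\eta}$, so Lemma~\ref{lCount} gives
\begin{equation}\label{eTheta}
\Theta_{q,\rho}(h)\ll\max\{1,K\}^4\lambda(L)^{-2}\leq X^{1+2\eta}q^{-2}\lambda(L)^{-2}.
\end{equation}

\subsection{Case (i)}
Here Poisson summation suffices, as in~\cite{TT,BTT}. Let $h\in\cF_T$ and take the Fourier transform with respect to $[\ ,\ ]$. The dual of $r_qL$ lies in $(3r_q)^{-1}L$, hence
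\[
\Theta_{q,\rho}(h)=K^4\overline\phi_q\int\Phi_q+O\Big(K^4\sum_{x\in L\setminus\{0\}}\big|\widehat\Phi_q\big(Kx/(3r_q)\big)\big|\Big).
\]
We have $\widehat\Phi_q(y)\ll_j(1+X^{-\eta}\|y\|)^{-j}$ for every $j$, and $\lambda(L)\gg q^{-1/2}T^{-3}$. The vectors with $\|x\|>3X^{3\eta}/K$ therefore contribute $O(X^{-10})$. For $Q/2<q\leq Q$, the remaining vectors come from forms $f\in\Lambda_{q,\rho}$ with
\[
0<\|f\|\ll T^3q^{1/2}X^{3\eta}K^{-1}\leq QX^{63\eta-1/4}=:B.
\]
We sum over $\rho$ and $q$, and use all three parts of Lemma~\ref{lBox}, with the identity in place of $h$. The error terms contribute
\[
\ll X^{1+\epsilon}Q^{-2}(B^4+QB^2)=X^\epsilon\big(Q^2X^{252\eta}+QX^{1/2+126\eta}\big).
\]
For $Q\ll Q_0$ this is $O(X^{1-174\eta+\epsilon})$. The main term, summed over $\rho$ and integrated over $\cF_T$, equals $M_q(1+O(T^{-2}))$. We conclude that
\begin{equation}\label{eCase1}
\sum_{q\leq Q_0}|S_q'-M_q|\ll X^{1-40\eta+\epsilon}.
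\end{equation}

\subsection{Case (ii)}
A short vector with non-zero discriminant determines $(q,\rho)$ up to a divisor function, which makes this case rare.

Fix $h\in\cF_T$, and restrict to $Q/2<q\leq Q$ and $y/2<\lambda(L)\leq y$, where $y\ll\lambda_0$. Then $\|h^{-1}e\|\leq E:=yQ^{1/2}$. Since $q$ divides the non-zero integer $\Disc e\ll E^4$, we have
\[
E\gg Q^{1/4}\gg X^{1/9}>T^9.
\]
In particular, only $O((\log X)^2)$ dyadic ranges occur. A given $e$ arises from at most $\nu(e)$ pairs $(q,\rho)$. By Lemma~\ref{lBox}(a),(b), the number of pairs is
\[
\ll X^\epsilon(E^4+T^9E^3)\ll X^\epsilon y^4Q^2.
\]
By~\eqref{eTheta}, each pair contributes $O(X^{1+2\eta}Q^{-2}y^{-2})$. Thus, uniformly for $h\in\cF_T$,
\begin{equation}\label{eCase2}
\sum_{\substack{q,\rho\\ \text{case (ii)}}}\Theta_{q,\rho}(h)\ll X^{1+2\eta+\epsilon}\lambda_0^2=X^{1-18\eta+\epsilon}.
\end{equation}

\subsection{Case (iii)}
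A short degenerate vector lies in a plane of short degenerate vectors. The alternating form shows that these cannot be very short unless $\Theta_{q,\rho}(h)$ vanishes.

Fix $h\in\cF_T$. Write $e=\ell^2\ell'$ with $\ell$ primitive, and put $q':=\gcd(q,\ct(e))$. Modulo each prime dividing $q/q'$, the point $\rho$ is the root of $\ell$. Hence the forms
\[
e_1:=q'\ell^2u,\qquad e_2:=q'\ell^2v
\]
lie in $\Lambda_{q,\rho}$. We have $\|e_i\|\ll q'\|\ell\|^2\ll\|e\|$, so the corresponding vectors of $L$ have norm $O(T^6\lambda(L))$.

Suppose that $\Theta_{q,\rho}(h)\neq0$. Then some $f\in\Lambda_{q,\rho}$ with $\Disc f\neq0$ gives a vector of $L$ of norm $O(K)$. The plane of forms divisible by $\ell^2$ is its own orthogonal complement, as one sees by moving $\ell$ to $u$, and it does not contain $f$. So $[e_i,f]/q$ is a non-zero integer for some $i$, and therefore $T^6\lambda(L)K\gg1$. The first inequality in~\eqref{eTheta} now gives
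\[
\Theta_{q,\rho}(h)\ll T^{12}\max\{1,K\}^6\leq X^{1140\eta}.
\]

For given $q$, the point $\rho$ is determined by $q'$, by $\ell$ and by its reduction modulo $q'$. Since $q'\|\ell\|^2\ll\|e\|\ll T^3q^{1/2}$, the number of $\rho$ in this case is
\[
\ll\sum_{q'\mid q}\psi(q')\frac{T^3q^{1/2}}{q'}\ll X^{60\eta}q^{1/2+\epsilon}.
\]
Summing over $q\leq X^{1/2+\eta}$ and using $\eta\leq10^{-4}$, we obtain
\begin{equation}\label{eCase3}
\sum_{\substack{q,\rho\\ \text{case (iii)}}}\Theta_{q,\rho}(h)\ll X^{3/4+1202\eta}\leq X^{7/8}.
\end{equation}

\subsection{Case (iv)}\label{ssBulk}
In this case the lattice stays away from the cusp and we can apply Lemma~\ref{lOrbit}.

Convolve the indicator of $\{g:\lambda(g)\geq\lambda_0\}$ with a fixed smooth probability density supported near the identity of $G(\R)$. This gives a $\cK$-invariant function $\chi:[G]\to[0,1]$ whose derivatives of each order are bounded independently of $X$. It equals $1$ where $\lambda(g)\geq2\lambda_0$ and vanishes where $\lambda(g)<\lambda_0/2$. By Mahler's criterion it has compact support. We also view $\chi$ as a function of symplectic lattices. Let
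\[
S_q'':=\sum_\rho\int_\cF\chi(L_{q,\rho}(h))\,\Theta_{q,\rho}(h)\,dh.
\]
On $\cF_T$, the effect of inserting $\chi$ is bounded by~\eqref{eCase2} and~\eqref{eCase3}. On $\cF\setminus\cF_T$ we use~\eqref{eTheta} with $\lambda(L)\geq\lambda_0/2$. This shows that
\begin{equation}\label{eInsert}
\sum_{q>Q_0}|S_q'-S_q''|\ll X^{1-18\eta+\epsilon}+X^{1+2\eta}\lambda_0^{-2}T^{-2}\sum_q\frac{\psi(q)}{q^2}\ll X^{1-18\eta+\epsilon}.
\end{equation}

The function $x\mapsto\phi_q(s_qx)$ on $V(\Z)$ is periodic modulo $r_q$. Extend it to $V(\widehat\Z)$ by continuity, and then by zero to a function $\xi_q$ on $V(\A_{\rm fin})$. Define
\[
\vartheta_q(g):=\sum_{x\in V(\Q)}\Phi_q(g_\infty^{-1}x/K)\,\xi_q(g_{\rm fin}^{-1}x),\qquad\varphi_q:=\chi\vartheta_q\in C_c^\infty([G]).
\]
Since $\phi_q$ is $\Gamma$-invariant, $\varphi_q$ is invariant under $\iota_q(\cK_0(q))$. Let $\gamma\in\Gamma$ and $\Lambda_{q,\rho}=\gamma^{-1}\Lambda_q$. The point $g=q^{1/2}s_q^{-1}\gamma h$ has lattice $L_{q,\rho}(h)$ and satisfies $\vartheta_q(g)=\Theta_{q,\rho}(h)$. Lemma~\ref{lOrbit} therefore gives
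\begin{equation}\label{eEqui}
S_q''=\psi(q)\int_{[G]}\varphi_q+O\big(\psi(q)q^{-\kappa}\cS(\varphi_q)\big).
\end{equation}

The bound~\eqref{eTheta} holds for $\vartheta_q(g)$ as well, with $\lambda(g)$ in place of $\lambda(L)$. By~\eqref{eSiegel} and~\eqref{eHaarTail}, and since $\Phi_q(0)=0$, we have
\[
\psi(q)\int_{[G]}\varphi_q=M_q+O\big(\psi(q)q^{-2}X^{1+2\eta}\lambda_0^2\big).
\]
The sum of this error term over $q$ is $O(X^{1-18\eta+\epsilon})$.

It remains to bound $\cS(\varphi_q)$. A left-invariant derivative of order $j$ acts on $\vartheta_q$ by applying $j$ linear vector fields to $\Phi_q$. This does not enlarge the support and costs a factor $O_j(X^{j\eta})$. On the support of $\chi$, the sum defining $\vartheta_q$ has $O(X^{620\eta})$ non-zero terms, by Lemma~\ref{lCount}. Moreover, $\varphi_q$ has level $r_q\leq X^\eta$. Hence~\eqref{eSob} gives
\[
\cS(\varphi_q)\ll X^{C\eta},\qquad C:=12N+620.
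\]
As $q>Q_0>X^{1/3}$, the error terms in~\eqref{eEqui} sum to $O(X^{1+(C+2)\eta-\kappa/3+\epsilon})$. We now fix
\[
\eta:=\min\Big\{10^{-4},\frac{\kappa}{3(C+20)}\Big\},
\]
so that $\sum_{q>Q_0}|S_q''-M_q|\ll X^{1-18\eta+\epsilon}$. Together with~\eqref{eTrunc}, \eqref{eCase1} and~\eqref{eInsert}, this proves Proposition~\ref{pSmooth}.\qed

\subsection{Proof of Theorems~\ref{tMain} and~\ref{tFields}}
Put $\delta:=\eta/5$ and $R:=X^{\eta/4}$. Let $(\mathcal V_p)_p$ be either $(\cU_p)_p$ or $(\cU'_p)_p$. For each $q\leq X^{1/2+\eta}$ choose any $Y_q\leq X$, $m_q\leq X^{\eta/2}$ and $a_q\in\Z$. Let $N_q$ be the value of $\Osum 1$ over the forms that lie in every $\mathcal V_p$ and satisfy
\begin{equation}\label{eCond}
0<\pm\Disc f\leq Y_q,\qquad\Disc f\equiv a_qq\md{m_qq}.
\end{equation}
Let $\mathfrak d_q$ be the product over $p$ of the measures of $\{f\in\mathcal V_p:\Disc f\in a_qq+m_qq\Z_p\}$. We claim that
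\begin{equation}\label{eSharp}
\sum_{q\leq X^{1/2+\eta}}|N_q-\sigma\mathfrak d_qY_q|\ll X^{1-\delta}.
\end{equation}

The forms counted are primitive, so $\nu_q(f)=1$ for each of them. By~\eqref{eNu} and the bound $O(Y^{1+\epsilon})$ for the number of orbits with $0<|\Disc f|\leq Y$, those with $|\Disc f|\leq2X^{1-\eta}$ contribute $O(X^{1-\eta+\epsilon})$ in total. For the others, we bound the indicator of $(0,Y_q/X]$ above and below by functions $W_q$ as in Definition~\ref{dWeights}, with $\int W_q=Y_q/X+O(X^{-\eta})$. Since $\sum_q\mathfrak d_q\ll X^\epsilon$, it suffices to prove the analogue of~\eqref{eSharp} with these smooth weights.

For square-free $r$, let $\phi_{q,r}$ be the indicator of the forms that satisfy the congruence in~\eqref{eCond} and lie outside $\mathcal V_p$ for every $p\mid r$. Then $\phi_{q,r}\leq1_r$. By inclusion--exclusion, the smoothed count equals
\[
\sum_r\mu(r)\Osum_f\nu_q(f)\phi_{q,r}(f)W_q\Big(\frac{\pm\Disc f}X\Big),
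\]
and the Chinese remainder theorem gives $\mathfrak d_q=\sum_r\mu(r)\mathfrak m(\nu_q\phi_{q,r})$. By~\eqref{eDiscq}, the restriction of $\phi_{q,r}$ to $\Lambda_q$ is periodic modulo $r^2m_q\Lambda_q$. For $r\leq R$ we have $r^2m_q\leq X^\eta$, so Proposition~\ref{pSmooth} applies. For $r>R$ we use Lemma~\ref{lTail} in both series. The total error is
\[
\ll RX^{1-10\eta}+X^{1+\epsilon}/R\ll X^{1-\delta},
\]
which proves~\eqref{eSharp}.

\emph{Theorem~\ref{tFields}.} Take $\mathcal V_p=\cU_p$, $a_q=0$ and $m_q\in\{1,2\}$, which covers all square-free moduli. A non-Galois cubic field contributes $2$ to $N_q$. There are $O(X^{1/2})$ cyclic cubic fields, and they contribute $O(X^{1/2+\epsilon})$ after summing over $q$. By Lemma~\ref{lLocal}, the estimate~\eqref{eSharp} is Theorem~\ref{tFields} with some constant in place of $C^\pm$. The modulus $1$ and the Davenport--Heilbronn theorem identify this constant as $C^\pm$.

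\emph{Theorem~\ref{tMain}.} Take $\mathcal V_p=\cU_p'$. There are $(h_3(D)-1)/2$ cubic fields of fundamental discriminant $D$, and none is Galois. Hence $N_q$ is the sum of $h_3(D)-1$ over the $D\in\cD^\pm(Y_q)$ with $D\equiv a_qq\md{m_qq}$. Let $n_q$ be the number of these $D$, and let $\mathfrak e_q$ be the product over $p$ of the measures of $\cD_p\cap(a_qq+m_qq\Z_p)$. The same inclusion--exclusion, applied to integers, gives
\[
\sum_q|n_q-\mathfrak e_qY_q|\ll RX^{1/2+\eta}+X^{1+\epsilon}/R\ll X^{1-\delta}.
\]
By Lemma~\ref{lLocal}, we have $\sigma\mathfrak d_q=c\,\mathfrak e_q$ with $c$ depending only on the sign. Taking $q=m_q=1$ shows that $c=c^\pm-1$. Therefore
\begin{equation}\label{eFinal}
\sum_q\big|N_q-(c^\pm-1)\mathfrak e_qY_q\big|\ll X^{1-\delta},\qquad\sum_q\big|N_q-(c^\pm-1)n_q\big|\ll X^{1-\delta}.
\end{equation}
Every divisor of a fundamental discriminant has the form $2^jq$ with $0\leq j\leq3$. The congruence $D\equiv2^jaq\md{2^jmq}$ is of type~\eqref{eCond}, with $m_q=2^jm\leq X^{\eta/2}$. Since $Y_q,m_q,a_q$ were arbitrary, Theorem~\ref{tMain} follows from the second estimate in~\eqref{eFinal}.\qed

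\section{The asymptotic}

We prove Theorem~\ref{tAsymp}. For $|D|\leq X$ we have
\[
(\chi_1*\chi_2)(|D|)=\sum_{\substack{q\mid D\\ q\leq\sqrt X}}\chi_1(q)\chi_2(|D|/q)+\sum_{\substack{q\mid D,\ q\leq\sqrt X\\ |D|>q\sqrt X}}\chi_2(q)\chi_1(|D|/q).
\]
For given $q$ and a given sign of $D$, the summands and the condition $D\equiv b\md m$ depend only on $D/q$ modulo a fixed integer. Splitting into residue classes and applying Theorem~\ref{tMain} with $Y=X$ and $Y=q\sqrt X$ proves~\eqref{eConv}.

Call $D>0$ \emph{special} if it has no prime factor congruent to $3$ modulo $4$. Genus theory gives
\[
h_2(D)=\tfrac12\,2^{\omega(D)}\quad(D<0),\qquad h_2(D)=\tfrac14\,2^{\omega(D)}\big(1+1_{\rm special}(D)\big)\quad(D>0).
\]
We have $2^{\omega(D)}=\tau(|D|)$, $\frac23\tau(|D|)$ or $\frac12\tau(|D|)$ according as $v_2(D)=0$, $2$ or $3$. Let $\chi_4$ be the non-principal character modulo $4$. For $D>0$, the product $2^{\omega(D)}1_{\rm special}(D)$ equals $(1*\chi_4)(D)$ if $D$ is odd, and twice this if $D$ is even. Since $h_6=h_2h_3$, applying~\eqref{eConv} in each class modulo $8$ gives
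\begin{equation}\label{eIndep}
\sum_{D\in\cD^\pm(X)}h_6(D)=c^\pm\sum_{D\in\cD^\pm(X)}h_2(D)+O(X^{1-\delta}).
\end{equation}

Every fundamental discriminant is uniquely a product of prime discriminants. Including $D=1$, we find that $Z(s)$ is the sum of $2^{\omega(D)}|D|^{-s}$ over both signs, and that $Z_1(s)$ is the same sum over special $D$. Similarly,
\[
\sum_D\mathrm{sgn}(D)\frac{2^{\omega(D)}}{|D|^s}=(1-2^{1-2s})\prod_{p>2}\Big(1+\frac{2\chi_4(p)}{p^s}\Big).
\]
Up to Dirichlet series that converge absolutely for $\Re s>1/2$, these three series are $\zeta(s)^2$, $\zeta(s)L(s,\chi_4)$ and $L(s,\chi_4)^2$. The hyperbola method then gives
\[
\sum_{D\in\cD^\pm(X)}2^{\omega(D)}=\Res_{s=1}\frac{Z(s)X^s}{2s}+O(X^{2/3}),\qquad
\sum_{\substack{D\in\cD^+(X)\\ \text{special}}}2^{\omega(D)}=\Res_{s=1}\frac{Z_1(s)X^s}{s}+O(X^{2/3}).
\]
Inserting these into~\eqref{eIndep} completes the proof.\qed

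\section{The lower bound}

We prove Theorem~\ref{tLower}. Let $w$ be the multiplicative function with $w(p)=1/(p+1)$ for all primes $p$, with $w(4)=1/3$ and $w(8)=1/6$, and with $w=0$ on the remaining prime powers. The first estimate in~\eqref{eFinal} shows that, uniformly for $d\leq X^{1/2}$,
\[
\sum_{\substack{D\in\cD^+(X)\\ d\mid D}}(h_3(D)-1)=w(d)\frac X{\pi^2}+O(X^{1-\delta}).
\]
The sequence is thus equidistributed in the sense of~\cite[Definition 1.6]{CKPS}, and the upper bound follows from~\cite[Theorem 1.9]{CKPS}.

For the lower bound we keep only odd $D$. For odd square-free $q$ write
\[
\sum_{\substack{D\in\cD^+(X)\text{ odd}\\ q\mid D}}(h_3(D)-1)=w(q)M+E_q,\qquad M:=\frac{2X}{3\pi^2}.
\]
By~\eqref{eFinal} we have $\sum_{q\leq X^{1/2+\delta}}|E_q|\ll X^{1-\delta}$.

Let $z:=X^\theta$, where $\theta\in(0,\delta/4]$ is a constant to be chosen. Let $P_1$ be the product of the primes $p\equiv1\md4$ with $p<z$, and let $P_3$ be the product of the primes $p\equiv3\md4$ with $p<\sqrt X$. As in~\cite{Wolke,CKPS}, we sort $D$ by its small prime factors. For $d\mid P_1$ with $d\leq z$, let $\Sigma_d$ be the sum of $h_3(D)-1$ over odd $D\in\cD^+(X)$ with $\gcd(D,P_1P_3)=d$.

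Such a $D$ is square-free and congruent to $1$ modulo $4$. It therefore has an even number of prime factors congruent to $3$ modulo $4$. Each of them is at least $\sqrt X$, so there are none. Also $D/d$ has at most $1/\theta$ prime factors, whence $F(D)\geq A^{-1/\theta}F(d)$. It follows that
\begin{equation}\label{eLow}
\sum_{D\in\cD^+(X)}(h_3(D)-1)F(D)\geq A^{-1/\theta}\sum_{d\mid P_1,\ d\leq z}F(d)\Sigma_d.
\end{equation}

We use two pairs of upper and lower sieve weights, all bounded by $1$ in absolute value. Put $U_1:=\prod_{p\mid P_1/d}(1-w(p))$ and $U_3:=\prod_{p\mid P_3}(1-w(p))$.
\begin{itemize}
\item For the primes dividing $P_1/d$, the fundamental lemma~\cite[Lemma 6.3]{IK} provides weights $\alpha^\pm$ of level $X^{\delta/4}$ with
\[
\sum_k\alpha^\pm_kw(k)=\big(1+O(e^{-\delta/(4\theta)})\big)U_1.
\]
\item For the primes dividing $P_3$, the half-dimensional sieve of Iwaniec~\cite{Iw} (see also~\cite[Chapters 11 and 14]{FI}) provides weights $\beta^\pm$ of level $X^{(1+\delta)/2}$ with
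\[
\sum_k\beta_k^-w(k)\geq\big(\mathfrak f(1+\delta)+o(1)\big)U_3,\qquad\sum_k\beta_k^\pm w(k)\ll U_3.
\]
Its lower bound function satisfies $\mathfrak f(s)>0$ precisely when $s>1$. This is where we need a level greater than $1/2$.
\end{itemize}
Write $\alpha^\pm(D):=\sum_{k\mid D}\alpha_k^\pm$, and similarly for $\beta^\pm$. By the vector sieve inequality of Br\"udern--Fouvry~\cite{BrF}, the indicator of $\gcd(D,P_1P_3/d)=1$ is at least
\[
\alpha^+(D)\beta^-(D)-\big(\alpha^+(D)-\alpha^-(D)\big)\beta^+(D).
\]
All moduli that arise are square-free and at most $X^{1/2+\delta}$. Hence
\[
\Sigma_d\geq w(d)MU_1U_3\big(\mathfrak f(1+\delta)+O(e^{-\delta/(4\theta)})+o(1)\big)+O\Big(\sum_{\substack{q\leq X^{1/2+\delta}\\ d\mid q}}|E_q|\Big).
\]
We fix $\theta$ so small that the factor in brackets is at least $\mathfrak f(1+\delta)/2$ for large $X$. We have $U_1U_3\gg1/\log X$, and the error terms contribute $O(X^{1-\delta+\epsilon})$ to~\eqref{eLow}. The right-hand side of~\eqref{eLow} is thus
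\[
\gg_A\frac X{\log X}\sum_{d\mid P_1,\ d\leq z}F(d)w(d).
\]

Finally, consider the divisors $d$ of $P_1$ that are composed of primes below $z^{1/(4A)}$, weighted by $F(d)w(d)$. The weighted mean of $\log d$ is at most $\frac14\log z+O_A(1)$. For large $X$, at least half of the total weight therefore lies on $d\leq z$, and so
\[
\sum_{d\mid P_1,\ d\leq z}F(d)w(d)\geq\frac12\prod_{2<p<z^{1/(4A)}}\big(1+F(p)w(p)\big)\gg_A\prod_{p\leq X}\Big(1+\frac{F(p)}p\Big).
\]
This proves the lower bound. The last assertion of the theorem is the case in which $F(p)=1$ for all $p\not\equiv3\md4$.\qed

\end{document}
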